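# SLE as a Classical Flow-Line: Mollification, Height Gap, and Convergence for Small κ

Claude

*Autonomous unpublished manuscript*

**Abstract.** Imaginary Geometry describes SLE$_\kappa$ and SLE$_\kappa(\rho)$ as flow-lines of the vector field $e^{ih/\chi}$, where $h$ is a Gaussian free field and $\chi=2/\sqrt\kappa-\sqrt\kappa/2$. Since $h$ is not a function, these curves are constructed from a coupling and not from a differential equation. We prove that, for all sufficiently small $\kappa>0$, they are limits of true solutions of the equation. If $h_\varepsilon$ is a mollification of $h$, then the integral curve of $e^{ih_\varepsilon/\chi}$ from a given point converges in probability, uniformly up to parametrization, to the flow-line of Imaginary Geometry. This confirms a prediction of Miller and Sheffield for small $\kappa$ and regularization by convolution. The height gap across the curve is identified through a differentiation theorem for Loewner chains coupled with the free field.

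## 1 Introduction and main results

### 1.1 Introduction

A flow-line of a smooth real function $\theta$ on a planar domain is a solution of
$$\eta'(s)=e^{i\theta(\eta(s))}.\tag{1}$$
Along a flow-line, $\theta$ equals the winding, that is, a continuous argument of the tangent. If $\psi$ is conformal, then $\psi^{-1}(\eta)$ is, up to parametrization, a flow-line of $\theta\circ\psi-\arg\psi'$.

Imaginary Geometry [D09, S16, MS16, MS17] gives a meaning to (1) when $\theta=h/\chi$ and $h$ is a Gaussian free field (GFF). For $\kappa\in(0,4)$, put
$$\chi=\frac2{\sqrt\kappa}-\frac{\sqrt\kappa}2,\qquad \lambda=\frac\pi{\sqrt\kappa},\qquad \lambda'=\lambda-\frac{\pi\chi}2=\frac{\pi\sqrt\kappa}4 .$$
One couples $h$ with a curve $\gamma$ of SLE$_\kappa$ type so that, given $\gamma$, the field is a GFF off the curve. Its boundary values are $\chi$ times the winding, minus $\lambda'$ on the left side and plus $\lambda'$ on the right side. The curve turns out to be a measurable function of $h$, and is called a flow-line of $h$. Equation (1) plays no part in this construction, and the height gap $2\lambda'$ has no counterpart for smooth fields.

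The basic question is therefore whether $\gamma$ is obtained by regularizing $h$, solving (1), and removing the regularization. This is how flow-lines are simulated in [MS16, Section 1], where Miller and Sheffield use piecewise linear projections of $h$ and state that they expect convergence.

At $\kappa=0$ the connection with (1) is understood. Krusell [K24] showed that SLE$_\kappa(\rho)$ satisfies a large deviation principle as $\kappa\to0+$, and that the minimizer of the rate function, the $\rho$-Loewner energy, solves (1) for an explicit harmonic function $\theta$. A similar description of multichordal SLE$_0$ is given in [ABKM20], and a flow-line identity for curves of finite energy in [VW20]. See [CHW26] for large deviations with several force points.

At $\kappa=4$ we have $\chi=0$, and flow-lines degenerate to level lines. There Schramm and Sheffield [SS09, SS13] proved convergence of the contour lines of the discrete GFF. The central step of their proof is a height gap lemma, obtained by showing that the field seen from the contour mixes. At $\kappa=2$, the winding field of the uniform spanning tree converges jointly with the tree [BLR20], but that discrete field is built from the curves and is not a regularization of $h$. We are not aware of an earlier convergence result for (1) with a regularized GFF, for any $\kappa\in(0,4)$.

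### 1.2 Main results

Fix a smooth radial probability density $\varphi$ supported in the unit disk. Let $\varphi_\varepsilon=\varepsilon^{-2}\varphi(\cdot/\varepsilon)$ and $h_\varepsilon=h*\varphi_\varepsilon$. Let $d$ be the uniform distance between oriented paths modulo re-parametrization. We say that $\eta_\varepsilon$ *converges to the arc* $\gamma$ if the infimum of $d(\tilde\eta,\gamma)$ over the initial arcs $\tilde\eta$ of $\eta_\varepsilon$ tends to $0$.

**Interior starting points.** Let $\gamma_z^\beta$ denote the flow-line of Imaginary Geometry from $z$ with angle $\beta$. For the whole-plane GFF this is a whole-plane SLE$_\kappa(2-\kappa)$.

**Theorem 1 (Convergence of flow-lines).** *There is $\kappa_0=\kappa_0(\varphi)>0$ such that the following holds for $0<\kappa<\kappa_0$. Let $h$ be a GFF with any harmonic mean on a domain $D$, or a whole-plane GFF modulo $2\pi\chi$ on $D=\mathbb C$. Fix $\beta\in\mathbb R$, an open set $U\Subset D$, and $z\in U$. Then, as $\varepsilon\to0+$, the solution of*
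$$\eta_\varepsilon'(s)=\exp\big(i\,h_\varepsilon(\eta_\varepsilon(s))/\chi+i\beta\big),\qquad\eta_\varepsilon(0)=z,$$
*converges in probability to $\gamma_z^\beta$ stopped on leaving $U$.*

**Remark 1.** Here $\kappa$ is fixed while $\varepsilon\to0+$, and $\chi$ is not renormalized. Since the convergence is in probability, it holds jointly for countably many starting points and angles.

**Chordal SLE$_\kappa(\rho)$.** Let $\Sigma=\mathbb C\setminus(-\infty,0]$. Choose a smooth function $\zeta_\varepsilon:\mathbb C\to[0,1]$ which vanishes on the slit and equals $1$ at distance at least $\varepsilon$ from it. For a GFF $h$ on $\Sigma$, put
$$\theta_\varepsilon=\zeta_\varepsilon h_\varepsilon/\chi .\tag{2}$$
The slit is then a flow-line of $\theta_\varepsilon$. We let $\eta_\varepsilon$ be its continuation from $0$.

**Theorem 2 (Chordal setting).** *Let $0<\kappa<\kappa_0$. Let $h$ be a GFF on $\Sigma$ with piecewise constant boundary values, equal near $0$ to $-\lambda'$ on the upper side of the slit and to $\lambda'$ on the lower side. Let $\gamma$ be its flow-line from $0$. Then $\eta_\varepsilon$ converges in probability to $\gamma$ stopped at any finite time before its first return to $\partial\Sigma$.*

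If the boundary values are $\mp\lambda'$ on the whole slit, then $\gamma$ is a chordal SLE$_\kappa$. If the lower value is changed to $\lambda'+\lambda\rho$ beyond a prime end $x_0$, then $\gamma$ is an SLE$_\kappa(\rho)$ with force point $x_0$. Theorem 2 thus extends the flow-line description of SLE$_0(\rho)$ with a boundary force point in [K24] to positive $\kappa$.

**The height gap.** Although $h_\varepsilon$ is continuous across $\eta_\varepsilon$, a gap appears in the limit, and it does not depend on $\varphi$.

**Corollary 1 (Height gap).** *In Theorem 2, take boundary values $\mp\lambda'$ on the whole slit and stop $\eta_\varepsilon$ at capacity time $1$. Let $\Psi$ be the Loewner map from $\mathbb H$ onto the remaining domain, sending $0$ to the tip. Let $m$ be the conditional mean of $h$ given the field within distance $2\varepsilon$ of the curve. Let $\Theta$ be the bounded harmonic extension of $\theta_\varepsilon$ from the boundary of the remaining domain. Then, locally uniformly in probability,*
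$$(m-\chi\Theta)(\Psi(w))\to\lambda'\big(1-\tfrac2\pi\arg w\big).$$

**Remark 2.** We do not obtain all $\kappa<4$, and we do not treat lattice projections. Smallness of $\kappa$ is essential in Proposition 2, which controls the driving function. Elsewhere we only use $\kappa<4/3$ and $\chi>2\Lambda$, with $\Lambda$ as in Proposition 1.

**Outline.** In Section 3 we bound the height gap by a constant independent of $\varepsilon$ and $\chi$. For large $\chi$ this gives subsequential limits whose boundary values differ from the correct ones by an unknown bounded function. In Section 4 we show that, if this function is not zero, one can zoom in and find an exact flow-line with a wrong angle. In Section 5 we show that a single such flow-line forces all flow-lines to have the same wrong angle, which contradicts reflection symmetry. Section 6 completes the proofs.

The strategy of first bounding the height gap, and of reading off its value from a martingale once it is known to be constant, is from [SS09]. Sections 4 and 5 replace the mixing argument used there. Local sets with bounded boundary values were studied for $\chi=0$ in [ASW19]. The counting of good scales simultaneously at all points is in the spirit of [GM21], and Lemma 3 uses Gács's decomposition of a sparse random set [G01].

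## 2 Preliminaries

### 2.1 The chordal Loewner equation

For a continuous function $W$ with $W_0=0$, let $\partial_tg_t=2/(g_t-W_t)$, $g_0(z)=z$, and let $K_t$ be the closed hulls, see [L05]. We write $f_t=g_t-W_t$ and $f_{s,t}=f_t\circ f_s^{-1}$. For real $x\ne0$, the function $X_u=f_{s,u}(x)$ solves $dX_u=2\,du/X_u-dW_u$ until it reaches $0$, in which case $x$ is *swallowed*. Before that time,
$$f_{s,t}'(x)=\exp\Big(-\int_s^t\frac{2\,du}{X_u^2}\Big).\tag{3}$$
In particular $f_{s,t}'\le1$, and $f_{s,t}'$ increases with $|x|$ on each half-line.

If driving functions converge uniformly on $[0,T]$ and the limit generates a simple curve, then the hulls converge in the Hausdorff metric [PW24, Lemmas 2.3 and 2.4].

### 2.2 Harmonic measure

Let $\Gamma\subset\mathbb C$ be closed, connected and unbounded. We write $\mathbf P_z$ and $\mathbf E_z$ for a planar Brownian motion $B$ started at $z$ and stopped on $\Gamma$. If $\Gamma$ meets the inner disk of an annulus with radii $r<R$, Beurling's estimate bounds the probability of crossing the annulus, in either direction, by $C(r/R)^{1/2}$. For the Green's function it gives
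$$G_{\mathbb C\setminus\Gamma}(z,y)\le C\Big(\frac{\operatorname{dist}(y,\Gamma)}{\operatorname{dist}(z,\Gamma)}\Big)^{1/2}\quad\text{if }\operatorname{dist}(y,\Gamma)\le\tfrac14\operatorname{dist}(z,\Gamma).\tag{4}$$

**Lemma 1.** *Suppose that the disks $B(x_j,r)$ all meet $\Gamma$, and that the disks $B(x_j,R)$ are disjoint and do not contain $z$. Then $\mathbf P_z[B\text{ visits }\bigcup_jB(x_j,r)]\le C(r/R)^{1/2}$.*

*Proof.* We may assume $R>4r$. Consider the successive passages of $B$ from a circle $\partial B(x_j,R/2)$ to $\partial B(x_j,R)$. During each one, $B$ is stopped with probability bounded below, so the expected number of passages is bounded. During each one, it visits $B(x_j,r)$ with probability at most $C(r/R)^{1/2}$. ∎

### 2.3 The GFF and its flow-lines

The GFF is normalized to have covariance $-\log|z-w|+O(1)$, and fields are viewed in $H^{-1}_{\rm loc}$. We use two standard facts, see [SS13].

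**(G1)** If $A$ is a local set, then given $A$ and the field on $A$, the field off $A$ is a harmonic function plus a zero-boundary GFF. This applies to sets revealed by an adapted exploration up to a stopping time.

**(G2)** Let $U\Subset V\Subset D$. Adding a function $H$ harmonic in $V$ changes the law of the GFF on $U$ to an equivalent one. The density and its inverse are bounded in $L^2$ in terms of $\sup_V|H|$, and they tend to $1$ as $\sup_V|H|\to0$.

For a conformal map $\psi$ we write $\psi^*h=h\circ\psi-\chi\arg\psi'$. We normalize angles so that a flow-line heading in the positive real direction has the value $-\lambda'$ on its left and $\lambda'$ on its right. This shifts the field of [MS16] by a constant. Define
$$\mathfrak h(w)=\chi(\pi-\arg w)+\lambda'\big(1-\tfrac2\pi\arg w\big)=\pi\chi+\lambda'-\tfrac2{\sqrt\kappa}\arg w .\tag{5}$$

**Theorem A** ([D09], [MS16, Theorems 1.1 and 1.2]). *Let $\hat h$ be a GFF on $\mathbb H$ with mean $\mathfrak h$. There is a unique coupling of $\hat h$ with a chordal SLE$_\kappa$ curve $\gamma$ such that, for every $t$, the field $(f_t^{-1})^*\hat h-\mathfrak h$ is a zero-boundary GFF independent of $\gamma[0,t]$. In this coupling the driving function is a measurable function $\Phi(\hat h)$ of the field.*

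The condition for dyadic $t$ already determines the coupling. Indeed, $\gamma$ is thin, so $\hat h$ is recovered from its restriction to the complement of $\gamma[0,t]$.

The flow-line of $h$ with angle $\beta$ is the flow-line of $h+\beta\chi$. Points of $\mathbb Q+i\mathbb Q$ are called rational.

**Theorem B** ([MS17]). *Let $\kappa<4/3$. The following hold a.s., for flow-lines stopped before they reach the boundary.*

1. *The curve $\gamma_z^\beta$ is simple, is a local set determined locally by $h$, and misses any other given point. It is covariant under $h\mapsto\psi^*h$. The map $h\mapsto-h(\bar\cdot)$ reflects flow-lines and negates their angles. In the whole plane, $\gamma_z^\beta$ tends to $\infty$ and meets $\gamma_z^{\beta+\pi}$ only at $z$. It has no initial arc in common with $\gamma_z^{\beta'}$ unless $\beta'-\beta\in2\pi\mathbb Z$.*
2. *Flow-lines with the same angle merge when they meet, and in the whole plane they do meet. Flow-lines from different points with angles $\beta$ and $\beta+\pi/2$ meet at most once. If they meet, the first crosses the second from left to right.*
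3. *For every $r>0$, every non-degenerate continuum meets, for some rational $w$, one of $\gamma_w^\beta$ and $\gamma_w^{\beta+\pi}$ before that curve leaves $B(w,r)$.*
4. *In the setting of Theorem A, stop $\gamma_z^0$ when it leaves a compact subset of $\mathbb H$. Given this arc and the boundary values along it, $\gamma$ merges into any prescribed subarc with positive probability.*

Parts 1 and 2 are contained in [MS17, Theorems 1.1, 1.2, 1.7, 1.9, 1.11 and 1.12]. The condition $\kappa<4/3$ makes the critical angle $\pi\kappa/(4-\kappa)$ smaller than $\pi/2$. Part 3 follows from continuity of space-filling SLE [MS17, Theorem 1.16], because the cell filled between two rational points is bounded by initial arcs of their flow-lines. Part 4 is [MS17, Lemma 3.9], see also [MW17, Lemma 2.5]. That lemma is applied to a path from $0$ which winds around the arc as often as is needed to make the height difference zero.

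### 2.4 Shadows

Let $\theta:\mathbb C\to\mathbb R$ be smooth. The field $e^{i\theta}$ has no zeros. By the Poincaré–Bendixson theorem, its flow-lines are simple, tend to $\infty$, and meet each flow-line of $\theta\pm\pi/2$ at most once.

A path *$\delta$-shadows* a simple arc $\gamma$ if it stays within distance $\delta$ of $\gamma$, and starts and ends within distance $\delta$ of the start and end of $\gamma$. Along such a path, the parameter of a nearest point of $\gamma$ has jumps of size $o(1)$ as $\delta\to0$. Hence an $o(1)$-shadow of $\gamma$ contains $o(1)$-shadows of all subarcs of $\gamma$. If two arcs cross, then sufficiently close shadows of them intersect.

**Lemma 2.** *Let $\theta_n:\mathbb C\to\mathbb R$ be smooth, and let $\eta_n$ be arcs of flow-lines of $\theta_n$ which $o(1)$-shadow a simple arc $\gamma$. Suppose that, at a dense set of points, $\gamma$ is crossed by arcs which are $o(1)$-shadowed by flow-lines of $\theta_n\pm\pi/2$. Then $d(\eta_n,\gamma)\to0$.*

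*Proof.* Take any subarc of $\gamma$, and a crossing arc through its interior. For large $n$, whenever the nearest-point parameter of $\eta_n$ traverses this subarc, in either direction, $\eta_n$ meets the shadow of the crossing arc. This happens at most once. Applying this to all arcs of a fine partition shows that the parameter is increasing up to an error $o(1)$. ∎

## 3 A priori estimates

The goal of this section is to bound the height gap, and to deduce tightness of the driving functions. We assume $\kappa<4/3$, so that $\lambda'<1$.

Let $\psi_0(w)=-w^2$ map $\mathbb H$ onto $\Sigma$, with $\arg\psi_0'=\arg w-\pi$. Let $h$ be the GFF on $\Sigma$ with boundary values $\mp\lambda'$. By (5), $\psi_0^*h$ has mean $\mathfrak h$. Let $\eta_\varepsilon$ be the flow-line of (2) from $0$, and let $W^\varepsilon$ be the driving function of $\psi_0^{-1}(\eta_\varepsilon)$. In the capacity parametrization, put
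$$\Gamma_t=(-\infty,0]\cup\eta_\varepsilon[0,t],\qquad\Psi_t=\psi_0\circ f_t^{-1}.$$

Let $A_t$ be the closed $2\varepsilon$-neighborhood of $\eta_\varepsilon[0,t]$, and let $\mathcal F_t^\varepsilon$ be generated by the curve up to time $t$ and the field on $A_t$. Solving (1) only uses the field within distance $\varepsilon$ of the curve, so (G1) applies to $A_\tau$ for stopping times $\tau$. Let $m_\tau$ be the corresponding harmonic function, and define
$$v_\tau^\varepsilon=\Psi_\tau^*m_\tau-\mathfrak h .$$
This function measures the deviation from the boundary values in Theorem A.

### 3.1 A bound for the height gap

For a closed connected set $\Gamma\supset(-\infty,0]$, let $\sigma$ and $\sigma'$ be the first times at which $B$ hits $\Gamma$ and its closed $4\varepsilon$-neighborhood, respectively. The next lemma holds for all $\Gamma$ at once, so its constant does not depend on $\chi$.

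**Lemma 3.** *There is $\Lambda_0=\Lambda_0(\varphi)$ such that, for every $R>1$, the following holds with probability tending to $1$ as $\varepsilon\to0+$. For all such $\Gamma$, and all $z$ with $|z|\le R$ and $\operatorname{dist}(z,\Gamma)\ge1/R$,*
$$\mathbf E_z\big|h_\varepsilon(B_{\sigma'})-\chi\theta_\varepsilon(B_\sigma)\big|\le\Lambda_0 .$$

*Proof.* The mean of $h$ contributes at most $2$, so we may assume that it is zero. For $j\ge0$, $r=2^j\varepsilon$ and $x\in\mathbb Z^2$, let
$$N_{j,x}=\sup\{|h_r(y)-h_{2r}(y')|:y,y'\in B(rx,10r)\}.$$
If $j=0$ and the disk meets the slit, we add to this the supremum of $|h_\varepsilon|$ over the disk.

By the Poincaré inequality and scaling, $N_{j,x}$ has bounded expectation. For the same reason, replacing $h$ by $h+g$, with $g$ in the Cameron–Martin space, changes $N_{j,x}$ by at most $C\|\nabla g\|_{L^2(B(rx,20r))}$. These disks have bounded overlap. Hence $\sum_{x\in S}N_{j,x}$ is Lipschitz with constant $C|S|^{1/2}$, and Gaussian concentration gives $a_0=a_0(\varphi)$ such that
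$$\mathbb P[N_{j,x}>a\text{ for all }x\in S]\le e^{-a|S|},\qquad a\ge a_0,\tag{6}$$
for every finite set $S$. Put $\ell=\log(1/\varepsilon)$. Gaussian tails and a union bound also show that, with probability tending to $1$,
$$N_{j,x}^2\le C\big(\ell+j+\log(2+|x|)\big)\quad\text{for all }j,x.\tag{7}$$

Let $N_j^*$ be the larger of the values $N_{j,x}$ at the two sites $rx$ nearest to $B_{\sigma'}$ and to $B_\sigma$. Let $J\ge0$ be minimal with $|B_\sigma-B_{\sigma'}|\le2^J\varepsilon$. Telescoping over scales bounds the difference in the lemma by $3\sum_{j\le J}N_j^*$. Beurling's estimate gives $\mathbf P_z[J\ge j]\le C2^{-j/2}$. The expectation is therefore at most
$$C\sum_{j\ge0}2^{-j/4}\,\mathbf E_z[(N_j^*)^2]^{1/2}.\tag{8}$$
Since $\mathbf P_z[\max|B|>u]\le C(R/u)^{1/2}$, (7) shows that the terms with $j\ge4\log_2\ell$ contribute $o(1)$. So does the event $\max|B|>1/\varepsilon$. It remains to prove, for $j<4\log_2\ell$ and integers $a_0\le a\le C\sqrt\ell$, that
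$$\mathbf P_z[N_j^*>a,\ \max|B|\le1/\varepsilon]\le Ce^{-c_1a}\tag{9}$$
for some constant $c_1>0$.

Fix $j$ and $a$. Let $Q=e^{2c_1a}$, and enlarge $a_0$ so that $a_0\ge10$ and $Q\ge4$. Define $d_0=1$, $D_k=Q^{k+1}d_k$ and $d_{k+1}=4D_k$. Put $S_0=\{x:N_{j,x}>a\}$ and
$$S_{k+1}=\{x\in S_k:d_k<|x-y|\le D_k\text{ for some }y\in S_k\}.$$
By induction, $x\in S_k$ is witnessed by $2^k$ distinct points of $S_0$ within distance $d_k/2$ of $x$. The number $n_k$ of possible witnessing sets satisfies $n_{k+1}\le9D_k^2n_k^2$. As $\log D_k\le C(k+1)^2\log Q$, we get $n_k\le Q^{C2^k}$ with an absolute constant $C$. If $c_1$ is small enough, (6) gives
$$\mathbb P[x\in S_k]\le e^{-a2^{k-1}}.$$
Take $k_*=\lceil\log_2\ell\rceil+1$. With probability tending to $1$, for all $j$ and $a$ under consideration, $S_{k_*}$ has no point with $|x|\le2\varepsilon^{-2}$. Note also that $2^j\varepsilon D_{k_*}\to0$.

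Each set $S_k\setminus S_{k+1}$ splits into clusters of diameter at most $d_k$ at mutual distances greater than $D_k$. Suppose that the site nearest to $B_{\sigma'}$ or $B_\sigma$ belongs to one of these clusters. Then $B$ visits a disk of radius $10rd_k$ about that cluster, and this disk meets $\Gamma$. For $k<k_*$, Lemma 1 bounds the probability of this event by $C(d_k/D_k)^{1/2}=CQ^{-(k+1)/2}$. Summing over $k$ proves (9), and hence bounds (8). ∎

**Proposition 1.** *Let $\Lambda=\Lambda_0+2$. Let $\tau=\tau(\varepsilon)$ be stopping times such that $\tau$ and $\sup_{[0,\tau]}|W^\varepsilon|$ are uniformly bounded. Then, on any given compact subset of $\mathbb H$, we have $|v_\tau^\varepsilon|\le\Lambda$ with probability tending to $1$.*

*Proof.* Let $w$ range over a compact set and put $z=\Psi_\tau(w)$. The Loewner equation and Koebe's theorem give $|z|\le R$ and $\operatorname{dist}(z,\Gamma_\tau)\ge1/R$ for a constant $R$.

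The curve $\Gamma_\tau$ is smooth up to its tip. After opening the tip by a square root, Kellogg's theorem shows that $\arg\Psi_\tau'(w)+\pi-\arg w$ is continuous on $\overline{\mathbb H}$. This function vanishes at $\infty$, and its boundary values are the winding of $\Gamma_\tau$, which is $\theta_\varepsilon$. So it equals $\Theta(z)=\mathbf E_z[\theta_\varepsilon(B_\sigma)]$. By (5),
$$v_\tau^\varepsilon(w)=m_\tau(z)-\chi\Theta(z)-\lambda'\big(1-\tfrac2\pi\arg w\big).\tag{10}$$

The function $m_\tau$ is harmonic in $\Sigma\setminus A_\tau$ and bounded at distance at least $4\varepsilon$ from $\Gamma_\tau$. Since $\varphi$ is radial,
$$\mathbf E_z[h_\varepsilon(B_{\sigma'})]-m_\tau(z)=(h-m_\tau,\mu),$$
where $\mu$ is the law of $B_{\sigma'}$ convolved with $\varphi_\varepsilon$. Let $G$ be the Green's function of $\Sigma\setminus A_\tau$. Given $\mathcal F_\tau^\varepsilon$, the right-hand side is a centered Gaussian. By superharmonicity and (4), its variance is
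$$\iint G\,d\mu\,d\mu\le\int G(z,y)\,\mu(dy)\le C(R\varepsilon)^{1/2}.$$
It is also harmonic in $z$, so it tends to $0$ locally uniformly in probability. Now apply Lemma 3 to (10). ∎

The maximum principle and (4) also give, for the same points $z$,
$$0\le G_{\mathbb C\setminus\Gamma_\tau}(z,\cdot)-G_{\Sigma\setminus A_\tau}(z,\cdot)\le C(R\varepsilon)^{1/2}.\tag{11}$$

### 3.2 The driving function

If the total capacity time of $\eta_\varepsilon$ is finite, then $W^\varepsilon$ is unbounded, and we regard its oscillation beyond that time as infinite. Put $\iota=10^{-3}$.

**Proposition 2.** *There is $\kappa_0=\kappa_0(\varphi)\in(0,4/3)$ such that, for $\kappa<\kappa_0$, we have $\chi>2\Lambda$ and the following holds. For all $s<t$, all integers $k\ge0$, and all $\mathcal F_s^\varepsilon$-measurable $Z_\varepsilon\in[0,1]$,*
$$\mathbb E\big[Z_\varepsilon;\ \operatorname{osc}_{[s,t]}W^\varepsilon>2k\iota\sqrt{t-s}\big]\le10^{-k}\,\mathbb E[Z_\varepsilon]+o(1),\qquad\varepsilon\to0+.$$

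*Proof.* We may assume that $\sup_{[0,s]}|W^\varepsilon|$ is bounded. This is trivial for $s=0$, and that case justifies the assumption for general $s$.

Put $r=\sqrt{t-s}$ and $\tau_0=s$. Let $\tau_{j+1}$ be the minimum of $t$ and the first time after $\tau_j$ at which $W^\varepsilon$ has moved by $\iota r$. The event in the statement implies $\tau_k<t$.

Let $f=f_{\tau_j,\tau_{j+1}}$, $w=iLr$ and $z=\Psi_{\tau_j}(w)$, where $L$ is a large absolute constant. By definition,
$$m_{\tau_{j+1}}(z)-m_{\tau_j}(z)=-\tfrac2{\sqrt\kappa}\arg\frac{f(w)}w-\chi\arg f'(w)+v^\varepsilon_{\tau_{j+1}}(f(w))-v^\varepsilon_{\tau_j}(w).$$
If $\tau_{j+1}<t$, the Loewner equation gives $f(w)=w\pm\iota r+O(r/L)$ and $f'(w)=1+O(L^{-2})$. We fix $L$ so that the first two terms on the right then have a sum of modulus at least $\chi\iota/(2L)$. By Proposition 1, outside an event of probability $o(1)$,
$$\tau_{j+1}<t\implies|m_{\tau_{j+1}}(z)-m_{\tau_j}(z)|\ge\frac{\chi\iota}{2L}-2\Lambda .\tag{12}$$

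The hull of $f$ has height at most $2r$. By Koebe's theorem, for small $\varepsilon$ there is an $\mathcal F^\varepsilon_{\tau_j}$-measurable disk about $z$, of radius comparable to $\operatorname{dist}(z,\Gamma_{\tau_j})$, which $A_{\tau_{j+1}}$ cannot meet. The two values of $m$ in (12) are conditional expectations of one radial average of $h$ over this disk. Given $\mathcal F^\varepsilon_{\tau_j}$, the variance of this average is bounded by an absolute constant. If $\chi$ is large, Chebyshev's inequality bounds the conditional probability of the event on the right of (12) by $1/10$. Iterating over $j<k$ proves the proposition. ∎

From now on $\kappa<\kappa_0$.

## 4 Explorations and their zooms

In this section we study the subsequential limits. We isolate the properties they inherit from Section 3, and prove a differentiation theorem for all processes with these properties.

### 4.1 Subsequential limits

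Let $\mathcal H$ be the compact space of harmonic functions on $\mathbb H$ bounded by $\Lambda$. Locally uniform convergence in $\mathcal H$ is the same as weak-$*$ convergence of boundary values.

**Definition 1.** An *exploration* is a random triple $(h,W,v)$. Here $h$ is a field on $\mathbb H$, $W$ is a driving function, and $v=(v_t)$ is a family in $\mathcal H$ indexed by the dyadic rationals $t\ge0$. With $\mathcal F_t$ generated by $(W,v)$ up to time $t$, we require, for dyadic $0\le s<t$:

- **(E1)** $(f_s^{-1})^*h-\mathfrak h-v_s$ is a zero-boundary GFF independent of $\mathcal F_s$.
- **(E2)** $\mathbb E\big[\exp\big(240\operatorname{osc}_{[s,t]}W/\sqrt{t-s}\big)\mid\mathcal F_s\big]\le2$.

We write $b_t\in L^\infty(\mathbb R)$ for the boundary values of $v_t$.

**Proposition 3.** *The set of laws of explorations is compact. As $\varepsilon\to0+$, the triples $(\psi_0^*h,W^\varepsilon,v^\varepsilon)$ are tight, and each subsequential limit is an exploration with $v_0=0$.*

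*Proof.* Proposition 2 gives tightness of $W^\varepsilon$ on bounded intervals. By Proposition 1, $v_t^\varepsilon$ differs from an $\mathcal F_t^\varepsilon$-measurable element of $\mathcal H$ by $o(1)$, locally uniformly in probability. We identify the two when taking limits.

The map $(h,W)\mapsto(f_t^{-1})^*h$ is continuous. Thus (G1) and (11) give (E1) in the limit, and (11) also gives $v_0=0$. Proposition 2, tested against continuous functions of the past, gives (E2), because $\sum_{k\ge0}e^{0.48(k+1)}10^{-k}<2$.

Finally, the set of all explorations is tight by (E2) and by (E1) at time $0$, and both conditions pass to weak limits. ∎

**Definition 2.** Let $P$ be the law of an exploration. Choose a dyadic time $s$, a scale $r\in2^{\mathbb Z}$, and a bounded $\mathcal F_s$-measurable probability density $Z$. The corresponding *zoom* of $P$ is the law under $Z\cdot P$ of
$$\Big(\big(f_s^{-1}(r\,\cdot)\big)^*h,\quad\big(r^{-1}(W_{s+r^2t}-W_s)\big)_t,\quad\big(v_{s+r^2t}(r\,\cdot)\big)_t\Big).$$
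The closure of the set of zooms of $P$ is denoted by $\mathcal C(P)$.

A zoom is an exploration, and a zoom of a zoom is a zoom. Zooming with a continuous density commutes with weak limits, and continuous densities are dense in $L^1$. Hence $\mathcal C(P)$ is compact and stable under zooms.

Let $P_c$ be the law of $(\hat h+c,\Phi(\hat h),v\equiv c)$, with $\hat h$ as in Theorem A.

**Theorem 3 (Differentiation).** *Let $P$ be the law of an exploration with $v_0=0$. Then either $P=P_0$, or $P_c\in\mathcal C(P)$ for some $c$ with $0<|c|\le\Lambda$.*

### 4.2 Basic properties

Let $\tau\in4^{-n}\mathbb N$ and $1\le k\le n$. We call $k$ *calm* for $(\tau,n)$ if the oscillation of $W$ over $[\tau-2\cdot4^{-k},\tau+4^{-n}]\cap[0,\infty)$ is at most $2^{-k}/10$.

**Lemma 4.** *For every exploration the following holds a.s. For every $T$, all large $n$, and all $\tau\in4^{-n}\mathbb N\cap[0,T]$, at least $n/2$ values of $k$ are calm. Moreover, no real point is swallowed, from any starting time.*

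*Proof.* Consider the intervals $I_j=[\tau-2\cdot4^{-j},\tau-2\cdot4^{-j-1}]$ for $1\le j<n$ and $I_n=[\tau-2\cdot4^{-n},\tau+4^{-n}]$, all intersected with $[0,\infty)$. Let $Y_j=|I_j|^{-1/2}\operatorname{osc}_{I_j}W$, with $Y_j=0$ if $|I_j|=0$.

The oscillation in the definition of a calm $k$ is at most $2\sum_{j\ge k}2^{-j}Y_j$. If more than $n/2$ values of $k$ are not calm, multiplying by $2^k$ and summing gives $4\sum_jY_j>n/20$. By (E2), this has probability at most $2^ne^{-3n}$. Since $8<e^3$, a union bound over $\tau$ and the Borel–Cantelli lemma prove the first claim.

Suppose a real trajectory $X$ first reaches $0$ at time $t$. For small $u$, let $O=\operatorname{osc}_{[t-u,t]}W$. The Loewner equation gives $|X|\le O$ on $[t-u,t]$ and $\int_{t-u}^t2/|X|\le O$. Hence $O\ge\sqrt{2u}$. Taking $\tau=4^{-n}\lfloor4^nt\rfloor$, we see that only boundedly many $k$ are calm, a contradiction. ∎

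The same computation shows that
$$\operatorname{osc}_{[0,1]}W\le\tfrac1{10}\implies|f_{s,1}(x)|>\tfrac12\quad\text{for all }s\le\tfrac12,\ x\in\mathbb R\setminus\{0\}.\tag{13}$$
Indeed, otherwise we would have both $|X|\le0.6$ on $[\frac12,1]$ and $\int_{1/2}^12/|X|\le0.6$.

**Lemma 5.** *For dyadic $s<t$, a.s. $b_t\circ f_{s,t}=b_s$ almost everywhere on $\mathbb R$.*

*Proof.* After a zoom we may take $s=0$. By (E1), the conditional mean of $h$ off $K_t$ given $\mathcal F_t$ is
$$M_t=(\mathfrak h+v_t)\circ f_t-\chi\arg f_t'.\tag{14}$$
Fix $x\in\mathbb R$, and let $X_y=(h-M_0)*\varphi_{y/2}(x+iy)$. These Gaussian variables have constant variance. Their covariance with any fixed smooth average of $h-M_0$ tends to $0$ as $y\to0+$. Thus $X_y\to0$ weakly in $L^2$.

On the event $\{\operatorname{dist}(x,K_t)>\delta\}\in\mathcal F_t$, we have $\mathbb E[X_y\mid\mathcal F_t]=(M_t-M_0)(x+iy)$ for small $y$. By Fatou's theorem, for almost every $x$ this converges a.s. on that event to $b_t(f_t(x))-b_0(x)$. This limit must agree with the weak limit, which is $0$. ∎

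**Lemma 6.** *Suppose there are constants $c,c'$ such that, a.s. for all dyadic $t$, $b_t=c$ on $\mathbb R^-$ and $b_t=c'$ on $\mathbb R^+$. Then $c=c'$, and the exploration has law $P_c$.*

*Proof.* In this case (14) reads
$$M_t=\text{const}-J\arg f_t-\chi\arg f_t',\qquad J=\frac2{\sqrt\kappa}+\frac{c'-c}\pi>0.$$
Fix $T$ and let $y>2\sqrt T+1$, so that $B(iy,1)$ does not meet $K_T$. Let $r_t$ be the conformal radius of $\mathbb H\setminus K_t$ at $iy$. Computing the conditional mean and variance of $h*\varphi(iy)$ shows that $N_t=M_t(iy)-M_0(iy)$ and $N_t^2+\log(r_t/r_0)$ are martingales on $[0,T]$.

As $y\to\infty$, the Loewner equation gives $yN_t\to-JW_t$ and $y^2\log(r_t/r_0)\to-4t$. The first quantity is bounded by $C(1+|W_t|)$ and the second by $C$. Hence $W_t$ and $J^2W_t^2-4t$ are martingales, and $W$ is a Brownian motion of speed $4/J^2$.

By Itô's formula, the drift of $M_t$ is $2(\chi-J+1/J)\operatorname{Im}(f_t^{-2})$. It must vanish, so $J-1/J=\chi$ and $J=2/\sqrt\kappa$. Thus $c=c'$ and $W$ drives an SLE$_\kappa$. Theorem A now identifies the law. ∎

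### 4.3 Proof of Theorem 3

We first make the boundary values constant on one side.

**Proposition 4.** *Let $\mathcal C$ be a compact set of laws of explorations which is stable under zooms, and let $F\subset[-\Lambda,\Lambda]$ be closed. Suppose that, for some $P\in\mathcal C$ and dyadic $T$, the set*
$$\{x\in(f_T(0-),0):b_T(x)\in F\}$$
*has positive measure with positive probability. Then there are $c\in F$ and $P'\in\mathcal C$ such that, $P'$-a.s., $b_t=c$ on $\mathbb R^-$ for all $t$. The same holds with left and right exchanged.*

*Proof.* Suppose the conclusion fails. Let $G_t$ be the event that $b_t$ is constant on $\mathbb R^-$ with value in $F$.

*Step 1: $Q[G_{1/2}]=0$ for every $Q\in\mathcal C$.* By Lemmas 4 and 5, $G_t$ implies $G_s$ for $s<t$, with the same constant. Suppose $Q[G_{1/2}]=q>0$. Divide $[0,\frac12]$ into $2^n$ equal intervals. One of them, $[s,s']$, satisfies $Q[G_{s'}\mid G_s]\ge q^{2^{-n}}$. Partitioning $G_s$ according to the value of the constant, we find a subevent $A_n\in\mathcal F_s$ with $Q[G_{s'}\mid A_n]\ge q^{2^{-n}}$, on which the constant is within $1/n$ of some $c_n\in F$.

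Zoom at time $s$, conditioning on $A_n$, at a scale $r$ with $nr^2\le s'-s$. Any limit of these zooms along which $c_n$ converges satisfies the conclusion. This is a contradiction.

*Step 2: almost constant boundary values are uniformly unlikely.* Consider the events
$$E_\delta=\Big\{\operatorname{osc}_{[0,1]}W\le\tfrac1{10},\quad\min_{c\in F}\int_{-1/\delta}^{-1/2}|b_1(x)-c|\,dx\le\delta\Big\}.$$
They are closed, and they decrease as $\delta\to0+$. On their intersection, $b_1$ is constant on $(-\infty,-\frac12)$ with value in $F$. By (13) and Lemma 5, this implies $G_{1/2}$. So the upper semicontinuous functions $Q\mapsto Q[E_\delta]$ decrease to $0$ on the compact set $\mathcal C$. We can therefore fix $\delta$ with $Q[E_\delta]\le2^{-16}$ for all $Q\in\mathcal C$.

We now work under $P$. For dyadic $\tau\ge2\cdot4^{-k}$, let $E(\tau,k)$ be the event $E_\delta$ for the triple zoomed at time $\tau-2\cdot4^{-k}$ and scale $2^{-k}$. It belongs to $\mathcal F_{\tau-4^{-k}}$. Since the density in a zoom is arbitrary, its conditional probability given $\mathcal F_{\tau-2\cdot4^{-k}}$ is at most $2^{-16}$.

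For fixed $\tau$, at least $n/4$ of the events with $k\le n$ thus occur with probability at most $2^n2^{-4n}$. By a union bound and the Borel–Cantelli lemma, a.s. for all large $n$,
$$\#\{k\le n:E(\tau,k)\text{ occurs}\}<n/4\quad\text{for all }\tau\in4^{-n}\mathbb N\cap[0,T].\tag{15}$$

*Step 3: a Lebesgue point violates (15).* With positive probability, $b_T$ has a Lebesgue point $x_0\in(f_T(0-),0)$ with value $c\in F$. Run the Loewner flow backwards from $x_0$ at time $T$. It reaches $0$ at some time $t>0$. The forward flow contracts real distances by (3), so $f_{t,T}(0-)=x_0$.

By (3) again, $p(y)=x_0-f_{t,T}(-y)$ is increasing and convex, with $p(0+)=0$ and $p(y)\le y$. Hence the image under $p$ of the uniform law on $[0,r]$ has a decreasing density. It is therefore a mixture of uniform laws on intervals $[0,r']$ with $r'\le r$. Since $x_0$ is a Lebesgue point,
$$\int_{-r}^0|b_T(f_{t,T}(x))-c|\,dx=o(r),\qquad r\to0+.\tag{16}$$

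Let $\tau=4^{-n}\lfloor4^nt\rfloor$, let $k$ be large and calm for $(\tau,n)$, and put $s=\tau-4^{-k}$. A trajectory started at time $s$ in $I=[-2^{-k}/\delta,-2^{-k}/2]$ stays at distance at least $0.4\cdot2^{-k}$ from $0$ until time $t$. Moreover $t-s\le2\cdot4^{-k}$. Thus $f_{s,t}'\ge e^{-25}$ on $I$, and $f_{s,t}(I)\subset[-C2^{-k}/\delta,0)$. Lemma 5 and (16) give
$$\int_I|b_s-c|\,dx=o(2^{-k}),$$
uniformly in $n$. So there is $k_0$, independent of $n$, such that $E(\tau,k)$ occurs for all calm $k\ge k_0$. By Lemma 4 there are at least $n/2-k_0$ such $k$. This contradicts (15).

The argument uses only (E2) and Lemmas 4 and 5, so it applies equally on the right. ∎

*Proof of Theorem 3.* If a.s. $v_T=0$ for all $T$, then $P=P_0$ by Lemma 6. Otherwise, note that $b_T$ vanishes outside $(f_T(0-),f_T(0+))$ by Lemma 5. Proposition 4 then applies to $\mathcal C(P)$ on one side, say the left, with $F=\{\delta\le|c|\le\Lambda\}$ for some $\delta>0$. It gives $c\neq0$ such that
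$$\mathcal C'=\{Q\in\mathcal C(P):Q\text{-a.s. }b_t=c\text{ on }\mathbb R^-\text{ for all }t\}$$
is non-empty. This set is compact and stable under zooms.

By (E2) and (13), $f_1(0+)>0$ with positive probability. So Proposition 4 applies to $\mathcal C'$ on the right, with $F=[-\Lambda,\Lambda]$. We obtain a member of $\mathcal C'$ with constant boundary values on both sides. By Lemma 6 it is $P_c$. ∎

## 5 From one flow-line to all flow-lines

The goal of this section is to exclude the second alternative in Theorem 3 for limits of $\eta_\varepsilon$. We use that solutions of (1) are determined locally by the field and cannot cross each other.

Let $\mathcal U$ be the compact family of conformal maps $\psi$ of $\mathbb H$ into $\mathbb C$ with $\psi(i)=0$ and $\log\psi'(i)=0$. By Koebe's theorem, $\psi(\mathbb H)\supset B(0,\frac12)$. Let $\hat h$ and $\gamma$ be as in Theorem A, and let $h^\psi$ be the field on $\psi(\mathbb H)$ with $\psi^*h^\psi=\hat h$. A *$(\psi,\varepsilon,\alpha)$-line* is the preimage under $\psi$ of an arc of a flow-line of $(h^\psi)_\varepsilon/\chi+\alpha$.

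**Definition 3.** A sequence $\varepsilon_n\to0$ *has offset $\alpha$* if there are $\psi_n\in\mathcal U$ with the following property. For all $0<s<t$ and $\delta>0$, the arc $\gamma[s,t]$ is $\delta$-shadowed by a $(\psi_n,\varepsilon_n,\alpha)$-line with probability tending to $1$.

**Lemma 7.** *Let $P$ be a subsequential limit in Proposition 3, and suppose that $P_c\in\mathcal C(P)$. Then some sequence has offset $c/\chi$.*

*Proof.* Zooms with continuous densities are dense in $\mathcal C(P)$, and each of them is a limit of the corresponding zooms of $(\psi_0^*h,W^\varepsilon,v^\varepsilon)$. A diagonal argument gives $\varepsilon_n$, $s_n$, $r_n$ and densities measurable with respect to $\mathcal G_n=\mathcal F_{s_n}^{\varepsilon_n}$, such that the zoomed triples $(h_n,W_n,v_n)$ converge in law to $P_c$.

Write $\Psi_{s_n}(r_nw)=a_n+l_n\psi_n(w)$ with $\psi_n\in\mathcal U$, and put $\varepsilon_n'=\varepsilon_n/|l_n|$. These objects are $\mathcal G_n$-measurable. We choose $\varepsilon_n$ after $s_n$, $r_n$ and the density. So we may assume that $\varepsilon_n'\to0$ in probability, and that the error in (11) tends to $0$ on compact sets in the zoomed coordinates. Since $\varphi$ is radial, the mollified equation is covariant under similarities. Hence, on any compact subset of $\mathbb H$ and with probability tending to $1$, the curve driven by $W_n$ is a $(\psi_n,\varepsilon_n',c/\chi)$-line for the field $h_n-c$.

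The density does not affect conditional laws given $\mathcal G_n$. By (G1), $h_n$ is conditionally a GFF in a subdomain of $\mathbb H$, with mean $\mathfrak h+c+o(1)$ on compact sets. By (11), it differs there from a GFF on $\mathbb H$ by an independent harmonic function of size $o(1)$. By (G2), we can therefore construct a copy $\hat h_n$ of $\hat h$, independent of $\mathcal G_n$, which agrees with $h_n-c$ on any given compact set with probability tending to $1$.

Now $(\hat h_n,W_n)$ converges in law to $(\hat h,\Phi(\hat h))$, and the law of $\hat h_n$ does not depend on $n$. Approximating $\Phi$ by continuous maps with Lusin's theorem shows that
$$W_n-\Phi(\hat h_n)\to0\quad\text{in probability.}\tag{17}$$
By Section 2.1, the Hausdorff distance between the corresponding hulls tends to $0$ in probability. So the arcs of the flow-line of $\hat h_n$ are shadowed by $(\psi_n,\varepsilon_n',c/\chi)$-lines with probability tending to $1$. Finally, $(\psi_n,\varepsilon_n')$ is independent of $\hat h_n$, so Fubini's theorem lets us replace it by a deterministic sequence. ∎

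In the rest of this section, $h$ is a whole-plane GFF modulo $2\pi\chi$. A *short arc* of angle $\beta\in\frac\pi2\mathbb Z$ is a compact subarc of $\gamma_w^\beta\setminus\{w\}$, with $w$ rational, traced before the curve leaves $B(w,\frac18)$.

**Lemma 8.** *Suppose $(\varepsilon_n)$ has offset $\alpha$. Then every subsequence has a further subsequence along which, a.s., every short arc of angle $\beta$ is $o(1)$-shadowed by flow-lines of $h_{\varepsilon_n}/\chi+\alpha+\beta$.*

*Proof.* We first work with $\hat h$. Choose a compact set $\mathcal K\subset\mathbb H$ which contains $\psi^{-1}(B(0,\frac14))$ for all $\psi\in\mathcal U$. Stop $\gamma_i^0$ when it leaves $\mathcal K$, and let $\xi$ be its part after the first exit from a fixed small disk about $i$.

Let $M$ be the event that $\xi$ is a subarc of $\gamma$. Let $S_n(\delta)$ be the event that $\xi$ is $\delta$-shadowed by a $(\psi_n,\varepsilon_n,\alpha)$-line. By assumption, $\mathbb P[M\setminus S_n(\delta)]\to0$ for every $\delta>0$.

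Let $\mathcal A_\delta$ be generated by the stopped curve $\gamma_i^0$ and the field within distance $2\delta$ of it. Then $S_n(\delta)\in\mathcal A_\delta$ for small $\delta$ and large $n$. For $\delta'<\delta$ and $q>0$, it follows that
$$\limsup_n\mathbb P[S_n(\delta)^c]\le\limsup_n\mathbb P[S_n(\delta')^c]\le\mathbb P\big[\mathbb P[M\mid\mathcal A_{\delta'}]<q\big].$$
The germ of a zero-boundary GFF at the boundary is trivial. So, as $\delta'\to0$, $\mathbb P[M\mid\mathcal A_{\delta'}]$ converges to the conditional probability of $M$ given the curve and its boundary values. This is a.s. positive by part 4 of Theorem B. Letting $\delta'\to0$ and then $q\to0$, we get $\mathbb P[S_n(\delta)]\to1$.

Now apply $\psi_n$. Consider the flow-line of $h^{\psi_n}$ from $0$ between its exits from $B(0,\delta)$ and $B(0,\frac18)$. With probability tending to $1$, it is $\delta$-shadowed by a flow-line of $(h^{\psi_n})_{\varepsilon_n}/\chi+\alpha$. This event depends only on the field in $B(0,\frac14)$, modulo $2\pi\chi$.

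On $B(0,\frac12)$, the field $h^{\psi_n}$ is a zero-boundary GFF plus an independent harmonic function. These harmonic functions form a tight family, since $\mathcal U$ is compact. By (G2), the same event has probability tending to $1$ for the whole-plane field. The law of that field is invariant under translations and addition of constants, which covers all $w$ and $\beta$. A diagonal subsequence finishes the proof. ∎

**Proposition 5.** *Suppose $(\varepsilon_n)$ has offset $\alpha$. Then the flow-line $\eta_n$ of $h_{\varepsilon_n}/\chi+\alpha$ from $0$ converges in probability to $\gamma_0^0$ stopped on leaving $B(0,\frac1{16})$. Moreover, $\alpha\in\pi\mathbb Z$.*

*Proof.* It suffices to prove a.s. convergence along a subsequence given by Lemma 8. By parts 2 and 3 of Theorem B, the flow-lines under consideration are crossed at a dense set of points by short arcs of perpendicular angle. So Lemma 2 turns every $o(1)$-shadow below into convergence in the metric $d$.

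*Step 1: traps.* For rational $w$, the curve $L_w=\gamma_w^{\pi/2}\cup\gamma_w^{-\pi/2}$ separates the plane. Flow-lines of angle $0$ cross it in only one direction, into what we call its forward side. Suppose two flow-lines of angle $0$ from rational points cross the same half of $L_w$ at distinct points. They merge afterwards. Together with the arc $T$ of $L_w$ between the crossing points, they bound a Jordan domain $\Delta$ on the forward side. We call $\Delta$ a *trap*.

Traps exist with positive probability. Indeed, by part 3 of Theorem B, $\gamma_w^{\pi/2}$ is crossed at distinct points either by two flow-lines of angle $0$ or by two of angle $\pi$. Adding $\pi\chi$ to the field turns the second case into a trap. By translation invariance, $0$ lies in a trap with positive probability.

Let $G_r$ be the event that $0$ lies in a trap whose three curves stay in $B(0,r)$, from their starting points until the trap is formed. These events increase with $r$. By scale invariance they have the same probability for all rational $r$, and this probability is positive. Thus they agree a.s. with an event in the germ $\sigma$-field at $0$, which is trivial. Hence $0$ lies a.s. in arbitrarily small traps.

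*Step 2: convergence.* Fix such a trap $\Delta\subset B(0,r)$ with $r$ small, and let $e$ be the exit point of $\gamma_0^0$ from $B(0,\frac1{16})$. The curve $\gamma_0^0$ cannot leave $\Delta$ through $T$. So it merges with the other two sides, and the three curves continue together to $e$.

Let $C$ be the closed path which runs along $T$, then along one side and on to $e$, and then back from $e$ along the other side. Orient it so that its winding number is $1$ on $\Delta$.

The arc $T$, and the two sides continued to $e$, are short arcs. They remain so when extended slightly past the crossing points. Approximate the extended arcs by Lemmas 8 and 2, and cut the approximations at their crossings. Join their two ends near $e$ by a line segment $\sigma_n$. We obtain closed paths $C_n$ with $d(C_n,C)\to0$. Let $T_n$ be the part approximating $T$.

For large $n$, the winding number of $C_n$ about $0$ is $1$. If $\eta_n$ meets one of the two approximating sides, it follows that side to $\sigma_n$, by uniqueness for (1). It can cross $T_n$ only in the forward direction, which increases the winding number. So, until it meets $\sigma_n$, the curve $\eta_n$ stays on $C_n$ or in the set where the winding number is at least $1$. This set lies in an $o(1)$-neighborhood of $\overline\Delta\cup C$.

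Since $\eta_n$ tends to $\infty$, it does meet $\sigma_n$. Thus an initial arc of $\eta_n$ is a $(2r+o(1))$-shadow of $\gamma_0^0$ up to $e$. Letting $r\to0$ and applying Lemma 2 proves the convergence.

*Step 3: symmetry.* The map $h\mapsto-h(\bar\cdot)$ preserves the law of $h$. It reflects both kinds of flow-lines and negates their angles. So the flow-line of $h_{\varepsilon_n}/\chi-\alpha$ from $0$ also converges to $\gamma_0^0$. Adding $2\alpha\chi$ to the field shows that $\eta_n$ converges to $\gamma_0^{2\alpha}$ as well. Hence $\gamma_0^0$ and $\gamma_0^{2\alpha}$ have an initial arc in common. By part 1 of Theorem B, $2\alpha\in2\pi\mathbb Z$. ∎

## 6 Proofs of the main results

Let $P$ be a subsequential limit in Proposition 3. If $P\ne P_0$, then Theorem 3 and Lemma 7 give a sequence with offset $c/\chi$, where $0<|c|/\chi\le\Lambda/\chi<\frac12$. This contradicts Proposition 5. So every subsequential limit equals $P_0$. Arguing as for (17), we conclude that, in the setting of Section 3,
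$$W^\varepsilon\to\Phi(\psi_0^*h)\quad\text{and}\quad v_t^\varepsilon\to0\qquad\text{as }\varepsilon\to0+,\tag{18}$$
locally uniformly in probability, for every dyadic $t$.

*Proof of Corollary 1.* Combine (18) with (10). ∎

*Proof of Theorem 1.* By (18) and Section 2.1, the hulls of $\psi_0^{-1}(\eta_\varepsilon)$ converge in probability, in the Hausdorff metric, to those of the flow-line. Taking $\psi_n=(\psi_0-\psi_0(i))/\psi_0'(i)$, we see that every sequence $\varepsilon_n\to0$ has offset $0$. Proposition 5 then proves the theorem for the whole-plane field with $z=0$, $\beta=0$ and $U=B(0,\frac1{16})$.

Invariance under scaling, translation and addition of constants gives all $z$, $\beta$ and bounded $U$. The event that an initial arc of $\eta_\varepsilon$ is close to the stopped flow-line depends only on the field, modulo $2\pi\chi$, in a neighborhood of $\overline U$. The case of a general domain therefore follows from (G1) and (G2). ∎

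*Proof of Theorem 2.* Suppose first that the boundary values are $\mp\lambda'$ on the whole slit. By (18), initial arcs of $\eta_\varepsilon$ shadow $\gamma[0,T]$ with an error tending to $0$ in probability. By parts 2 and 3 of Theorem B, $\gamma$ is crossed at a dense set of points by flow-lines of angles $\pm\pi/2$ from rational points. By Theorem 1, these are limits of flow-lines of $\theta_\varepsilon\pm\pi/2$. Lemma 2, applied along a.s. convergent subsequences, gives convergence in the metric $d$.

For general boundary values, let $U\ni0$ be a bounded open set whose closure meets the slit only in the interior of the part near $0$ where the values are $\mp\lambda'$. Near $\overline U$, the difference between the two means agrees with an element of the Cameron–Martin space. The two laws are therefore equivalent there, and convergence in probability up to the exit from $U$ is preserved. Countably many such sets $U$ contain every arc of $\gamma$ which ends before its first return to the boundary. This completes the proof. ∎
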